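\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\title[Positive scalar curvature]{On positive scalar curvature and connective $KO$-theory of elementary abelian $2$-groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exam}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{nota}[thm]{Notation}

\newcommand{\zed}{\mathbb{Z}}
\newcommand{\field}{\mathbb{F}}
\newcommand{\real}{\mathbb{R}}
\newcommand{\RP}{\mathbb{R}P}
\newcommand{\cala}{\mathcal{A}}
\newcommand{\MSpin}{\mathit{MSpin}}
\newcommand{\form}[1]{\langle #1\rangle}
\newcommand{\hyp}{\mathsf{h}}
\newcommand{\arf}{\mathsf{e}}
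\newcommand{\scal}{\mathrm{scal}}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}

\begin{abstract}
The Gromov--Lawson--Rosenberg conjecture is proved for elementary abelian $2$-groups of arbitrary rank. The result covers all closed manifolds of dimension at least five, including those which are not spin or not orientable; the spin case was known up to rank three. The conjecture for spin manifolds with right-angled Coxeter fundamental group follows.
\end{abstract}

\maketitle

\section{Introduction}

The connective real $K$-homology of a finite group $G$ governs the existence of metrics of positive scalar curvature on spin manifolds with fundamental group $G$. The Gromov--Lawson--Rosenberg conjecture \cite{Ro91} asserts that, in dimensions at least five, the only obstruction is the equivariant index $\alpha$ of the Dirac operator on the universal cover. This is a principal motivation for the calculations of $ko^*(BG)$ and $ko_*(BG)$ by Bruner and Greenlees \cite{BG}. For an elementary abelian $2$-group $V$ these groups are known in every rank, and Powell \cite{Po} has described the cohomology functorially, by means of a detection theorem. The difficulty has been to realize the classes geometrically.

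The main result of this paper (Theorem \ref{thm:main}) settles the problem for every such $V$: \emph{a closed connected manifold of dimension at least five with fundamental group $(\zed/2)^r$ admits a metric of positive scalar curvature if and only if either its universal cover is not spin or its index $\alpha$ vanishes.} The conjecture for spin manifolds is deduced for all right-angled Coxeter groups, for the groups $(\zed/2)^r\times\zed^k$ (Corollary \ref{cor:graph}) and for the groups $SL_2(\field_{2^r})$ (Corollary \ref{cor:finite}). By contrast, it fails for $\zed/3\times\zed^4$ \cite{Sch}.

For spin manifolds, rank zero is Stolz's theorem \cite{St92} and rank one is due to Rosenberg and Stolz \cite{RS94}. Ranks two and three are treated in Malhotra's thesis \cite{Ma}, the former jointly with Joachim; the thesis also deals with the image of $ko_*(BV)$ in the periodic theory for all ranks. No case of higher rank appears to have been published. The other finite $2$-groups for which the conjecture has been proved have rank at most two \cite{BGS,Ma,BGR}. It holds for all finite groups after multiplication by a power of the Bott manifold \cite{RS95}, but this operation annihilates the classes which cause the difficulty here. Twisted spin structures were considered for cyclic groups in \cite{BGi}. The case of oriented manifolds with fundamental group $V$ and non-spin universal cover is due to Botvinnik and Rosenberg \cite{BR} and Joachim \cite{Jo}, and is quoted below. For odd primes see \cite{BR,Ha}, and for a survey see \cite{St22}.

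The proof has two parts. The first shows that the kernel of the index on twisted $ko$-homology is generated by real projective spaces and by the image of a natural map $H_{n+6}(-;\field_2)\rightarrow ko_n(-)$ (Theorem \ref{thm:structure}). This map is introduced in Section \ref{sect:theta}. The twists are classified by $\zed/4$-valued quadratic forms (Section \ref{sect:forms}), and the calculation proceeds one orthogonal summand at a time. In the untwisted case it is a reformulation of results going back to Ossa \cite{Os} and Yu \cite{Yu} (see also \cite{BG,Br,Ma}).

The second part follows Stolz's strategy of realizing classes by a transfer. By the first part, it is enough that the transfers be surjective in mod-$2$ homology. Section \ref{sect:transfer} associates a transfer to each non-zero $v\in V$, using families of real projective spaces which degenerate in the manner of Milnor hypersurfaces. Their total spaces have positive scalar curvature (Appendix \ref{sect:curvature}). A polynomial in $H^*(BV;\field_2)$ killed by all these transfers vanishes to high order at every point of $V$. The Schwartz--Zippel lemma with multiplicities then bounds its degree by $10$, independently of the rank and the twist (Section \ref{sect:mult}). The resulting condition $n+6\geq 11$ is exactly the range $n\geq5$ of the conjecture.

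\section{Eilenberg--MacLane classes}
\label{sect:theta}

Write $\field$ for $\field_2$, $H_*$ for homology with coefficients in $\field$ and $\beta\in ko_8$ for the Bott element. In statements concerning $ko$-homology, spectra are localized at $2$, bounded below and of finite type.

Let $A_1$ be a finite spectrum with cells in dimensions between $0$ and $6$ whose cohomology is free of rank one over the subalgebra $\cala(1)$ of the Steenrod algebra $\cala$ \cite{DM}. Let $A_1\rightarrow S^6$ be the projection to its top cell.

\begin{defn}
For a spectrum $Z$, let $\Theta\pi_n(Z)$ be the image of the induced map $\pi_{n+6}(A_1\wedge Z)\rightarrow\pi_n(Z)$. For a spectrum $Y$, define subgroups of $ko_n(Y)$ as follows:
\begin{enumerate}
\item $\Theta_n(Y):=\Theta\pi_n(ko\wedge Y)$;
\item $D_n(Y)$ consists of the classes whose image in $KO_n(Y)$ is divisible by every power of $2$.
\end{enumerate}
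\end{defn}

The subgroup $\Theta\pi_n(Z)$ is natural in $Z$, and $D_n(Y)$ is natural for $ko$-module maps $ko\wedge Y\rightarrow ko\wedge Y'$.

\begin{lem}
\label{lem:theta}
\
\begin{enumerate}
\item If $Z$ is a wedge of suspensions of $H\field$, then $\Theta\pi_*(Z)=\pi_*(Z)$.
\item There is a surjection $H_{n+6}(Y)\twoheadrightarrow\Theta_n(Y)$, natural for $ko$-module maps, which act on homology through $H\field\wedge_{ko}-$. Moreover, $\beta\,\Theta_n(Y)=0$.
\end{enumerate}
\end{lem}

\begin{proof}
The first statement holds because $A_1\rightarrow S^6$ is surjective in homology. The $ko$-module $A_1\wedge ko$ has cohomology $\cala$, hence is equivalent to $H\field$; this gives the second.
\end{proof}

Call $Y$ \emph{free} if $H^*(Y)$ is $\cala(1)$-free. Then $ko\wedge Y$ is a wedge of suspensions of $H\field$, so $ko_*(Y)=\Theta_*(Y)$. By \cite{AM}, a bounded-below $\cala(1)$-module is free if and only if it is acyclic for both $Q_0=Sq^1$ and $Q_1=Sq^1Sq^2+Sq^2Sq^1$. In particular, the tensor product of a $Q_0$-acyclic module and a $Q_1$-acyclic module is free. Lemma \ref{lem:theta} has the following immediate consequence.

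\begin{lem}
\label{lem:freefibre}
If $\phi:Y\rightarrow Y'$ is surjective in homology and has free fibre, then the kernel of $\phi_*:ko_n(Y)\rightarrow ko_n(Y')$ lies in $\Theta_n(Y)$, and $\phi_*\Theta_n(Y)=\Theta_n(Y')$.
\end{lem}

\begin{lem}
\label{lem:tower}
Let $Y_s\rightarrow\dots\rightarrow Y_1\rightarrow Y_0$, with $s\geq1$, be maps which are zero in homology and have free cofibres, and let $t$ be their composite. Suppose that the Adams spectral sequence for $ko_*(Y_0)$ collapses at $E_2$. Then $t_*:ko_n(Y_s)\rightarrow ko_n(Y_0)$ has image in the Adams filtration $F^s$ and kernel in $\Theta_n(Y_s)$.
\end{lem}

\begin{proof}
The spectra $Z_i=ko\wedge Y_i$ form the beginning of an Adams resolution $Z_\bullet$ of $Z_0$, which gives the statement on the image.

Suppose that $x'\in\pi_*Z_{i-1}$, with $i\geq2$, comes from $Z_i$ and maps to zero in $Z_{i-2}$. Then $x'=\partial c$ for a class $c\in E_1^{i-2}$ with $d_1c=0$. By the collapse, $c$ is an infinite cycle, so $x'$ lifts to every $Z_j$. Thus $x'$ has infinite Adams filtration and is zero. Applying this for $i=2,\dots,s$ shows that a class in the kernel of $t_*$ already vanishes in $Z_{s-1}$. It therefore comes from the fibre of $Y_s\rightarrow Y_{s-1}$, which is free.
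\end{proof}

\section{Quadratic forms and Thom spectra}
\label{sect:forms}

Let $V$ be an elementary abelian $2$-group of rank $r$ and $\xi$ a virtual real representation of $V$, also regarded as a bundle over $BV$. Identify $H^*(BV)$ with the polynomial algebra on the dual of $V$. The symbol $\sigma$ denotes the sign representation of $\zed/2$, and also tautological line bundles.

\begin{nota}
Set $X:=\Sigma^{-\dim\xi}BV^\xi$, with Thom class $U\in H^0(X)$. Then $\Omega_n(\xi):=\MSpin_n(X)$ is the bordism group of closed $n$-manifolds $M$ with a map $f:M\rightarrow BV$ and a spin structure on $TM+f^*\xi$. Such a manifold also defines a class $[M]\in ko_n(X)$, by the orientation $\MSpin\rightarrow ko$.
\end{nota}

For $v\in V$, let $\xi_v^-$ be the $(-1)$-eigenspace of $v$ on $\xi$, and put $q(v):=\dim\xi_v^-\in\zed/4$. Decomposing $\xi$ into characters shows that
\[
q(v+w)=q(v)+q(w)+2b(v,w)
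\]
for a symmetric $\field$-valued bilinear form $b$, with $b(v,v)\equiv q(v)\equiv w_1(\xi)(v)\pmod 2$. The form $q$ is \emph{even} if $w_1(\xi)=0$, and \emph{odd} otherwise. A vector $v$ is \emph{characteristic} if $b(v,w)=b(w,w)$ for all $w$.

\begin{defn}
For $v\in V$ and $n\geq0$ with $n+1+q(v)\equiv0\pmod4$, let $\RP^n_v$ denote $\RP^n\subset B\zed/2\stackrel{v}{\rightarrow}BV$, with any spin structure on $T\RP^n+\xi$. (This bundle is stably a multiple of $4\sigma$.) Let $\Pi_n(X)\subset ko_n(X)$ be the $\zed_{(2)}$-submodule generated by the classes $[\RP^n_v]$ with $v$ characteristic.
\end{defn}

If $\xi$ and $\xi'$ have the same form, then $w_1$ and $w_2$ of $\xi-\xi'$ vanish on all cyclic subgroups of $V$, hence vanish. The resulting Thom isomorphism respects $D_n$, $\Theta_n$ and $\Pi_n$. It is therefore harmless to write $X(q)$ for $X$ and to choose $\xi$ as convenient. Orthogonal sums of forms correspond to smash products.

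\begin{exam}
\label{exam:blocks}
\
\begin{enumerate}
\item The form $\form{j}$ on $\zed/2$ is that of $j\sigma$. Thus $X\form{j}=\Sigma^{-j}P_j$, where $P_j$ is the stunted projective spectrum with cells in dimensions $\geq j$. Write $P=P_1=\RP^\infty$, so that $P_0=P_+$.
\item Let $\chi_1,\chi_2$ be the coordinate characters of $(\zed/2)^2$. The form $\hyp$ is that of $\chi_1+\chi_2-\chi_1\chi_2$, and $\arf$ is that of $\chi_1+\chi_2+\chi_1\chi_2$. These are twice the non-degenerate $\field$-valued forms of Arf invariant $0$ and $1$ respectively.
\end{enumerate}
\end{exam}

\begin{lem}
\label{lem:classify}
A form with no orthogonal summand $\form0$ is isomorphic to one of the following, where $a\geq0$ and $0$ denotes the form of rank zero:
\begin{enumerate}
\item $q_0\oplus\hyp^{\oplus a}$, with $q_0$ one of $0$, $\form2$, $\arf$;
\item $q_0\oplus\form3^{\oplus a}$, with $q_0$ one of $\form3$, $\form2\oplus\form1$, $\form1^{\oplus c}$ $(c\geq1)$.
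\end{enumerate}
\end{lem}

\begin{proof}
On the radical of $b$, the form is a homomorphism to $2\zed/4$. Hence the radical is $0$ or $\form2$. If $q$ is even, the classification of quadratic forms over $\field$ gives (1). If $q$ is odd, a complement to the radical has a $b$-orthonormal basis, so is a sum of copies of $\form1$ and $\form3$. Together with $\form2\oplus\form1\cong\form2\oplus\form3$, this gives (2).
\end{proof}

\section{Background on the index obstruction}
\label{sect:index}

In this section $\xi$ is an actual representation. The index is the composite
\[
\alpha:\Omega_n(\xi)\rightarrow KO_n(X)\cong KO^V_{n+\dim\xi}(EV_+\wedge S^\xi)\rightarrow KO^V_{n+\dim\xi}(S^\xi).
\]
It sends $(M,f)$ to the equivariant Clifford-linear index of the Dirac operator on the covering classified by $f$. For $\xi=0$ it is the usual invariant in $KO_n(\real V)$; for the twisted case, see \cite{Ro91} and \cite[Section 2.3]{HJ}.

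\begin{nota}
Let $\Omega_n^+(\xi)\subset\Omega_n(\xi)$ be the subgroup represented by manifolds admitting positive scalar curvature. Let $ko_n^+(X)$ be the image of $\Omega_n^+(\xi)\otimes\zed_{(2)}$ in the $2$-local group $ko_n(X)$.
\end{nota}

Since $f^*\xi$ is flat, the Lichnerowicz formula gives $\Omega_n^+(\xi)\subset\ker\alpha$. The following results are used for the converse.

\begin{thm}
\label{thm:background}
\
\begin{enumerate}
\item \cite{GL}, \cite[Theorem 3.3]{RS94}. Let $(M,f)$ represent a class of $\Omega_n^+(\xi)$, where $n\geq5$, $M$ is connected and $f$ is an isomorphism on $\pi_1$. Then $M$ admits positive scalar curvature. The analogous statement holds for twisted oriented bordism when the universal cover of $M$ is not spin.
\item \cite{St92}. For $V=0$, the kernel of $\alpha$ is $\Omega_n^+$.
\item \cite{ABP}. At the prime $2$, the map $\MSpin\rightarrow ko$ has a section.
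\item \cite{St94}. At the prime $2$, the transfer $\MSpin\wedge\Sigma^8BPSp(3)_+\rightarrow\MSpin$, which forms total spaces of $\mathbb{H}P^2$-bundles, factors through a split surjection of spectra onto the fibre of $\MSpin\rightarrow ko$.
\end{enumerate}
\end{thm}

\begin{prop}
\label{prop:reduction}
If $D_n(X)\subset ko_n^+(X)$, then the kernel of $\alpha$ on $\Omega_n(\xi)$ is $\Omega_n^+(\xi)$.
\end{prop}

\begin{proof}
It suffices to prove this after inverting $2$ and after localizing at $2$.

Invert $2$. If $q$ is odd, $X$ is contractible. If $q$ is even, the bottom cell $S^0\rightarrow X$ is an equivalence. For a spin manifold $N$ with trivial map to $BV$, the index restricts on the trivial subgroup to $|V|$ times the ordinary index of $N$. Thus Theorem \ref{thm:background}(2) applies.

Localize at $2$. The kernel of the last map in the definition of $\alpha$ is a quotient of $KO^V_{n+1+\dim\xi}(\widetilde EV\wedge S^\xi)$, and $2$ acts invertibly on this group. Indeed, a non-trivial subgroup of $V$ has a non-trivial character $\chi$; the Euler class $e=8(1-\chi)$ of $8\chi$ satisfies $e^2=16e$ and is invertible in the geometric fixed points of equivariant $KO$ at that subgroup.

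Hence a class in $\ker\alpha$ maps to $D_n(X)$. By hypothesis, after subtracting a class of $\Omega_n^+(\xi)$, it maps to zero in $ko_n(X)$. By Theorem \ref{thm:background}(4), smashed with $X$, it is then represented by an $\mathbb{H}P^2$-bundle with isometric structure group. Shrinking the fibres gives positive scalar curvature.
\end{proof}

\section{The $ko$-homology of the Thom spectra}
\label{sect:structure}

Call the form $q$ \emph{good} if $D_n(X)\subset\Pi_n(X)+\Theta_n(X)$ for all $n$, where $X=X(q)$. This section shows that every form is good. Recall that $H^*(P_j)$ has basis $x^k$, $k\geq j$, with $Q_0x^k=kx^{k+1}$ and $Q_1x^k=kx^{k+3}$. Recall also that the map $P_j\rightarrow P_{j+1}$ acts on bordism by passing to the zero set of a transverse section of $\sigma$.

\begin{lem}
\label{lem:margolis}
\
\begin{enumerate}
\item If $q$ is odd, then $H^*X(q)$ is $Q_0$-acyclic.
\item If $q$ is $\hyp$ or $\arf$, then $H^*X(q)=\field[x,y]U$ has $Q_0$-homology spanned by $U$ and $Q_1$-homology spanned by $zU$, where $z=x^2+xy+y^2$.
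\end{enumerate}
\end{lem}

\begin{proof}
The statements on $Q_0$ follow from $Q_0U=w_1(\xi)U$ and the K\"unneth theorem, taking $w_1(\xi)$ as a coordinate if it is non-zero. In (2), $Q_1U=(x^2y+xy^2)U$. The module is free over $\field[x^2,y^2]$ on $U,xU,yU,zU$, and
\[
Q_1U=y^2\cdot xU+x^2\cdot yU,\qquad Q_1(xU)=x^2\cdot zU,\qquad Q_1(yU)=y^2\cdot zU.
\]
This is the Koszul complex of the regular sequence $(x^2,y^2)$.
\end{proof}

\begin{prop}
\label{prop:base}
Let $q$ be one of $0$, $\form1$, $\form2$, $\form3$, $\arf$. Then $q$ is good, the Adams spectral sequence for $ko_*(X)$ collapses at $E_2$, and $D_n(X)\cap F^s\subset2^s\Pi_n(X)$ for $s\geq1$.
\end{prop}

\begin{proof}
The case of rank zero is clear, since $D_n(S^0)=0$.

For $q=\form{j}$, $j=1,2,3$, the classical calculation of $ko_*(P_j)$ (see \cite{Da}) gives the following. The spectral sequence collapses. If $n\geq0$ and $n+1+j\equiv0\pmod4$, the $n$-stem is a single finite $h_0$-tower starting in filtration zero. For the other $n\geq0$, the map $ko_n(X)\rightarrow KO_n(X)$ is an isomorphism, so $D_n(X)=0$. In the first case $ko_n(X)$ is cyclic with $F^s=2^sko_n(X)$, and it is generated by $[\RP^n]$, since this class is non-zero in homology.

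For $q=\arf$, the classes $U$, $Sq^2U=zU$ and $Sq^3U$ span an $\cala(1)$-submodule $N$ of $H^*(X)$. By Lemma \ref{lem:margolis}, its inclusion is an isomorphism on $Q_0$- and $Q_1$-homology, so $H^*(X)$ is the sum of $N$ and a free module. By \cite{Mar}, $ko\wedge X\simeq Z\vee K$, where $K$ is a wedge of suspensions of $H\field$ and
\[
H^*(Z)\cong\cala\otimes_{\cala(1)}N\cong H^*(\Sigma^{-4}ko\langle4\rangle).
\]
The $E_2$-term for $Z$ thus consists of an infinite $h_0$-tower in each stem $4k$, a class in each stem $8k+5$, and its $h_1$-multiple, for $k\geq0$. Linearity over $h_0$ and $h_1$ excludes differentials. The class detecting $\beta$ maps the $n$-stem of this chart bijectively to the $(n+8)$-stem for $n\geq0$, whereas $\pi_*K\subset\Theta_*(X)$ is killed by $\beta$. It follows that $KO_n(X)\cong\pi_nZ$ is finitely generated for $n\geq0$, and that $D_n(X)=\pi_nK$. This group meets $F^1$ trivially.
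\end{proof}

\begin{prop}
\label{prop:even}
The forms $q_0\oplus\hyp^{\oplus a}$, with $q_0$ one of $0$, $\form2$, $\arf$, are good.
\end{prop}

\begin{proof}
The virtual representation defining $\hyp$ is trivial on $L=\ker\chi_2$. The transfer for $L$ therefore gives a map $X(\hyp)\rightarrow BL_+\rightarrow S^0$, of degree $2$ on the bottom cell. Let $C$ be its cofibre, so that $H^*(C)$ is an extension of a class $\iota$ of degree zero by $\Sigma H^*X(\hyp)$. Then $Sq^1\iota=\Sigma U$ and $Sq^2\iota=\Sigma\ell U$ for some linear form $\ell$. Since $Sq^2U=xyU$,
\[
Q_1\iota=\Sigma(xy+\ell^2)U\neq0.
\]
For degree reasons, this cycle is not a boundary in $\Sigma H^*X(\hyp)$. Lemma \ref{lem:margolis} now shows that $C$ is free.

For $a\geq1$, Lemma \ref{lem:tower} applies to $Y_i=X(q_0)\wedge X(\hyp)^{\wedge i}$, giving $t:Y_a\rightarrow Y_0$. The bottom cells give $j:Y_0\rightarrow Y_a$, with $tj=2^a$ and $j_*\Pi_n(Y_0)\subset\Pi_n(Y_a)$. If $x\in D_n(Y_a)$, then $t_*x\in D_n(Y_0)\cap F^a$, so $t_*x=2^ap$ for some $p\in\Pi_n(Y_0)$, by Proposition \ref{prop:base}. Hence $x-j_*p\in\ker t_*\subset\Theta_n(Y_a)$.
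\end{proof}

\begin{prop}
\label{prop:oddbase}
The forms $\form1^{\oplus c}$, $c\geq1$, and $\form2\oplus\form1$ are good.
\end{prop}

\begin{proof}
Let $\epsilon:P_+\rightarrow S^0$ and $\rho:P_+\rightarrow P$ be the projections, and $\tau:P_+\rightarrow S^0$ the transfer. Then $\tau-2\epsilon=\lambda\rho$, where $\lambda:P\rightarrow S^0$ is the Kahn--Priddy map. In the cohomology of the cofibre of $\lambda$, the operation $Q_1$ sends the bottom class to $\Sigma x^2$, so this module is $Q_1$-acyclic. As $H^*(P)$ is $Q_0$-acyclic, Lemma \ref{lem:tower} applies, for $c\geq2$, to
\[
t=\lambda^{\wedge(c-1)}\wedge1:P^{\wedge c}\rightarrow P.
\]

For $k\equiv3\pmod4$, let $\delta_c\in ko_k(P^{\wedge c})$ be the class of the diagonal map on $\RP^k$. Under $P^{\wedge c}=\Sigma^cX(\form1^{\oplus c})$, it corresponds to the common zero set of $c$ sections of $\sigma$. This is $\RP^{k-c}_v$ with $v=(1,\dots,1)$, or is empty, so it belongs to $\Pi_{k-c}$. The double cover $S^k$ bounds over $P^{\times(c-1)}$, whence $(\lambda\wedge1)_*\delta_c=-2\delta_{c-1}$ and $t_*\delta_c=(-2)^{c-1}\delta_1$.

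If $x\in D_k(P^{\wedge c})$, Proposition \ref{prop:base} shows that $t_*x$ is a multiple of $2^{c-1}\delta_1$ when $k\equiv3\pmod4$, and is zero otherwise. Subtracting a multiple of $\delta_c$ in the first case leaves a class in $\ker t_*\subset\Theta_k(P^{\wedge c})$. Thus $\form1^{\oplus c}$ is good.

The complex Thom class of $2\sigma$ gives a map $ko\wedge X\form2\rightarrow ku$. In cohomology it is induced from the monomorphism of $\cala(1)$-modules
\[
\cala(1)/\cala(1)(Q_0,Q_1)\rightarrow H^*X\form2
\]
with image spanned by $U$ and $x^2U$, whose cokernel is $Q_1$-acyclic. Smashing with $X\form1$ gives
\[
\phi:ko\wedge X(\form2\oplus\form1)\rightarrow ku\wedge\Sigma^{-1}P,
\]
whose fibre has $\cala$-free cohomology. By Lemma \ref{lem:theta}(1), $\ker\phi_*\subset\Theta_*$.

The group $ku_n(\Sigma^{-1}P)$ is cyclic for even $n\geq0$ and is zero otherwise. The characteristic vectors $(0,1)$ and $(1,1)$ have $q=1$ and $q=3$, so they provide a class $[\RP^n_v]$ in each even degree $n\geq0$. Its image under $\phi_*$ is non-zero in $H_n(\Sigma^{-1}P)$, hence is a generator. Thus $ko_n=\Pi_n+\Theta_n$ for this form.
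\end{proof}

\begin{lem}
\label{lem:steps}
\
\begin{enumerate}
\item If $q$ is odd and good, then $q\oplus\form3$ is good.
\item If $q$ and $q\oplus\form1$ are good, then $q\oplus\form0$ is good.
\end{enumerate}
\end{lem}

\begin{proof}
Let $v$ range over the characteristic vectors of $q$. The characteristic vectors of $q\oplus\form1$ and of $q\oplus\form3$ are the $(v,1)$. Those of $q\oplus\form0$ are the $(v,0)$ and the $(v,1)$.

For (1), take $X\form3=\Sigma P_{-1}$. The map $P_{-1}\rightarrow P_0\rightarrow S^0$ is injective in cohomology. Its cokernel has basis $x^k$, $k\geq-1$, $k\neq0$, and is $Q_1$-acyclic. By Lemma \ref{lem:margolis}(1), the induced map $\phi:X(q\oplus\form3)\rightarrow\Sigma X(q)$ satisfies the hypotheses of Lemma \ref{lem:freefibre}. It sends $[\RP^{n+1}_{(v,1)}]$ to $[\RP^n_v]$, and every spin structure on the latter occurs. Hence, given $x\in D_{n+1}$, the class $\phi_*x$ is the image of an element of $\Pi_{n+1}+\Theta_{n+1}$. This element differs from $x$ by a class in $\ker\phi_*\subset\Theta_{n+1}$.

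For (2), the equivalence $(\epsilon,\rho):P_+\rightarrow S^0\vee P$ gives
\[
ko_nX(q\oplus\form0)\cong ko_nX(q)\oplus ko_{n-1}X(q\oplus\form1),
\]
compatibly with $D$ and $\Theta$. It sends $[\RP^n_{(v,0)}]$ to $([\RP^n_v],0)$ and $[\RP^n_{(v,1)}]$ to $([\RP^n_v],[\RP^{n-1}_{(v,1)}])$. Thus the image of $\Pi_n$ contains $\Pi_n\oplus\Pi_{n-1}$.
\end{proof}

\begin{thm}
\label{thm:structure}
For every $V$, $\xi$ and $n$, there is an inclusion
\[
D_n(X)\subset\Pi_n(X)+\Theta_n(X).
\]
\end{thm}

\begin{proof}
By Lemma \ref{lem:steps}(2) and induction on the dimension of the radical, it suffices to treat the forms of Lemma \ref{lem:classify}. The even ones are good by Proposition \ref{prop:even}. The odd ones are good by Propositions \ref{prop:base} and \ref{prop:oddbase}, together with Lemma \ref{lem:steps}(1).
\end{proof}

\section{Projective transfers}
\label{sect:transfer}

\begin{nota}
For $v\in V$, define $m(v)\in\{3,4,5,6\}$ by $m(v)+q(v)\equiv0\pmod4$.
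\end{nota}

Fix $v\neq0$ and write $m=m(v)$. Let $W=V\times(\zed/2)^2$, and let $\lambda_1,\lambda_2$ be the characters of the last two factors. Define (virtual) representations of $W$ by
\[
E=\lambda_1+\lambda_2+\det\xi_v^-+\real^{m-2},\qquad\mu=\lambda_1\lambda_2,\qquad\zeta=\xi+E-\mu-1.
\]
The projective bundle $\pi:P(E)\rightarrow BW$ has fibre $\RP^m$, tautological line bundle $\sigma$ and vertical tangent bundle $T_\pi=E\sigma-1$. Let $g:P(E)\rightarrow BV$ be the sum of the projection to $BV$ and the map $P(E)\stackrel{\sigma}{\rightarrow}B\zed/2\stackrel{v}{\rightarrow}BV$.

\begin{lem}
\label{lem:spin}
The virtual bundles $\zeta-T_\pi+\mu\sigma$ and $g^*\xi$ over $P(E)$ differ by a spin bundle of dimension zero.
\end{lem}

\begin{proof}
The first is $\xi+(E-\mu)(1-\sigma)$ and the second is $\xi-\xi_v^-(1-\sigma)$. Their difference is $\nu-\nu\sigma$, where $\nu=E-\mu+\xi_v^-$. By construction $w_1(\nu)=0$, and $d=\dim\nu$ is divisible by $4$. With $u=w_1(\sigma)$, this gives $w_1(\nu\sigma)=du=0$ and $w_2(\nu\sigma)=w_2(\nu)+\binom{d}{2}u^2=w_2(\nu)$.
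\end{proof}

The Pontryagin--Thom map of $\pi$ and the zero section of $\mu\sigma$ give maps
\[
BW^\zeta\rightarrow P(E)^{\zeta-T_\pi}\rightarrow P(E)^{\zeta-T_\pi+\mu\sigma}.
\]
Set $Y_v=\Sigma^{-\dim\xi}BW^\zeta$. For $R=\MSpin$, $ko$ or $H\field$, composing with the Thom isomorphism of Lemma \ref{lem:spin} and with $g$ defines an $R$-module map
\[
T_v:R\wedge Y_v\rightarrow R\wedge X.
\]
These maps are compatible with $\MSpin\rightarrow ko\rightarrow H\field$.

\begin{prop}
\label{prop:positive}
The image of $T_v:ko_n(Y_v)\rightarrow ko_n(X)$ lies in $ko_n^+(X)$.
\end{prop}

\begin{proof}
By Theorem \ref{thm:background}(3), it suffices to consider classes coming from $\MSpin_n(Y_v)$. Such a class is represented by a closed manifold $B\rightarrow BW$ of dimension $n-m+1$. Its image is represented by the zero set of any transverse section of $\mu\sigma=\mathrm{Hom}(\sigma,\mu)$ over $P(E|_B)$.

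Choose a section $\gamma$ of $\mathrm{Hom}(E,\mu)\cong E\mu$ over $B$, transverse to zero, and restrict it to the tautological line. Under $P(E)=P(E\mu)$, the zero set consists of the lines orthogonal to $\gamma$. Since $m\geq3$, Proposition \ref{prop:curvature} shows that it is cut out transversally and admits positive scalar curvature.
\end{proof}

\begin{prop}
\label{prop:kernel}
Let $f\in H^*(BV)$ be a homogeneous polynomial such that $fU$ vanishes on the image of $T_v:H_*(Y_v)\rightarrow H_*(X)$. Then $f(x+uv)$ has degree at most $m(v)$ in the indeterminate $u$.
\end{prop}

\begin{proof}
Put $y_i=w_1(\lambda_i)$, $\ell=w_1(\xi_v^-)$ and $u=w_1(\sigma)$. Then $g^*f=f(x+uv)=\sum_kf_k(x)u^k$, and the hypothesis says that
\begin{equation}
\label{eqn:push}
\sum_kf_k\,\pi_!\big((u+y_1+y_2)u^k\big)=0\quad\text{in } H^*(BV)[y_1,y_2].
\end{equation}
The class $\pi_!(u^k)$ is the component of degree $k-m$ of $w(E)^{-1}$. Hence the coefficient of $f_k$ in (\ref{eqn:push}) is the component of degree $k-m+1$ of
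\[
\frac{1+y_1+y_2}{(1+y_1)(1+y_2)(1+\ell)}=\frac{1}{1+\ell}\Big(1+\sum_{i,j\geq1}y_1^iy_2^j\Big).
\]
Suppose that the largest $k$ with $f_k\neq0$ satisfies $k\geq m+1$. The part of (\ref{eqn:push}) of degree $k-m+1$ in $y_1,y_2$ is then
\[
f_k\sum_{\substack{i+j=k-m+1\\ i,j\geq1}}y_1^iy_2^j.
\]
This is non-zero, a contradiction.
\end{proof}

\begin{rem}
The generic fibre of the hypersurface over $B$ is $\RP^{m-1}$. The degenerate fibres matter for this argument. For $\xi=0$, a bundle of $\RP^3$'s with a fibrewise spin structure, formed from an oriented $4$-plane bundle, has $\pi_!(u^8)=\overline w_5=0$. It would therefore fail to detect the coefficient $f_8$.
\end{rem}

\section{A multiplicity calculation}
\label{sect:mult}

The multiplicity $\mathrm{mult}_v(f)$ of a polynomial $f$ at $v\in V$ is the least degree of a monomial of $f(x+v)$. The following is the Schwartz--Zippel lemma with multiplicities of Dvir, Kopparty, Saraf and Sudan, for the field $\field$.

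\begin{lem}
\label{lem:SZ}
\cite{DKSS}
A non-zero polynomial $f$ of degree $d$ in $r$ variables over $\field$ satisfies $\sum_{v\in\field^r}\mathrm{mult}_v(f)\leq2^{r-1}d$.
\end{lem}

\begin{prop}
\label{prop:surjective}
The map $\bigoplus_{v\neq0}H_d(Y_v)\rightarrow H_d(X)$ given by the $T_v$ is surjective for $d\geq11$. If $\xi=0$, it is surjective for $d\geq8$.
\end{prop}

\begin{proof}
Suppose that $f\neq0$ is homogeneous of degree $d$ and that $fU$ vanishes on the image. For $v\neq0$, Proposition \ref{prop:kernel} gives $f(x+uv)=\sum_{k\leq m(v)}f_k(x)u^k$, with $f_k$ homogeneous of degree $d-k$. Setting $u=1$ shows that $\mathrm{mult}_v(f)\geq d-m(v)$. Also $\mathrm{mult}_0(f)=d$. By Lemma \ref{lem:SZ},
\[
2^rd-\sum_{v\neq0}m(v)\leq2^{r-1}d.
\]
Let $\overline m$ be the average of $m(v)$ over all $v\in V$. Since $m(0)=4>0$, it follows that $d<2\overline m$.

If $\xi=0$, then $\overline m=4$. If $q$ is odd, half the vectors have $m(v)\in\{3,5\}$, so $\overline m\leq\frac12(5+6)=\frac{11}2$. If $q$ is even, then $q/2$ is a quadratic form over $\field$, which vanishes on at least a quarter of $V$ (for instance by Lemma \ref{lem:classify}). In this case $\overline m\leq\frac14\cdot4+\frac34\cdot6=\frac{11}2$.
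\end{proof}

\begin{cor}
\label{cor:theta}
There is an inclusion $\Theta_n(X)\subset ko_n^+(X)$ for $n\geq5$. If $\xi=0$, this holds for all $n$.
\end{cor}

\begin{proof}
Suppose that $n\geq5$, or that $\xi=0$ and $n\geq2$. By Lemma \ref{lem:theta}(2) and Proposition \ref{prop:surjective} with $d=n+6$, the group $\Theta_n(X)$ is the sum of the $T_v\Theta_n(Y_v)$. Proposition \ref{prop:positive} gives the inclusion.

For $n\leq1$, the group $ko_n(BV_+)$ is a sum of copies of $ko_n$ and $ko_n(P)$, on which $\beta$ acts injectively. Hence $\Theta_n(BV_+)=0$.
\end{proof}

\section{Positive scalar curvature for elementary abelian $2$-groups}
\label{sect:main}

\begin{thm}
\label{thm:bordism}
Let $\xi$ be a real representation of an elementary abelian $2$-group. For $n\geq5$, the kernel of $\alpha$ on $\Omega_n(\xi)$ is $\Omega_n^+(\xi)$. If $\xi=0$, this holds for all $n\geq0$.
\end{thm}

\begin{proof}
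For $n\geq2$, the space $\RP^n$ has positive scalar curvature, so $\Pi_n(X)\subset ko_n^+(X)$. If $\xi=0$, then $\Pi_n(X)=0$ for $n<3$. Theorem \ref{thm:structure} and Corollary \ref{cor:theta} therefore give $D_n(X)\subset ko_n^+(X)$ in the stated ranges, and Proposition \ref{prop:reduction} applies.
\end{proof}

\begin{thm}
\label{thm:main}
Let $M$ be a closed connected smooth manifold of dimension $n\geq5$ whose fundamental group is an elementary abelian $2$-group $V$.
\begin{enumerate}
\item If the universal cover $\widetilde M$ is spin, then $M$ admits a metric of positive scalar curvature if and only if $\alpha(M)=0$.
\item If $\widetilde M$ is not spin, then $M$ admits a metric of positive scalar curvature.
\end{enumerate}
\end{thm}

\begin{proof}
Let $f:M\rightarrow BV$ classify $\widetilde M$.

(1) The sequence $H^2(BV)\rightarrow H^2(M)\rightarrow H^2(\widetilde M)$ is exact, so $w_1(M)$ and $w_2(M)$ come from $BV$. Any pair of classes in $H^1(BV)$ and $H^2(BV)$ occurs as $(w_1,w_2)$ of a representation, since $\chi+\chi'+3\chi\chi'$ has $w_1=0$ and $w_2=w_1(\chi)w_1(\chi')$. Hence $TM+f^*\xi$ is spin for some $\xi$, and $\alpha(M)$ is the index of the resulting class in $\Omega_n(\xi)$. The statement follows from Theorems \ref{thm:bordism} and \ref{thm:background}(1).

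(2) The orientable case is the theorem of \cite{BR,Jo}. Otherwise, write $V=V'\times\zed/2$ with $V'=\ker w_1(M)$. The twisted oriented bordism group is then the unoriented bordism group $\mathfrak N_n(BV')$. By Theorem \ref{thm:background}(1), it suffices to show that this group is generated by manifolds of positive scalar curvature.

As an $\mathfrak N_*$-module, $\mathfrak N_*(BV')$ is generated by products of real projective spaces. The ring $\mathfrak N_*$ is generated by even-dimensional real projective spaces and Dold manifolds, which have positive scalar curvature. Only products of $n$ circles remain. Comparing Stiefel--Whitney numbers shows that $\RP^1\times\RP^1\rightarrow B(\zed/2)^2$ is bordant to the union of four copies of $\RP^2$, mapped by the four homomorphisms $\zed/2\rightarrow(\zed/2)^2$. Multiplying by the other circles completes the proof.
\end{proof}

Since Theorem \ref{thm:bordism} has no dimension restriction for $\xi=0$, it also applies to certain infinite groups $\Gamma$. Here $\alpha$ takes values in the $KO$-theory of the maximal real group $C^*$-algebra $C^*\Gamma$.

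\begin{cor}
\label{cor:graph}
Let $\Gamma$ be a graph product of finitely many copies of $\zed/2$ and $\zed$, for example a right-angled Coxeter group or $(\zed/2)^r\times\zed^k$. A closed connected spin manifold of dimension at least five with fundamental group $\Gamma$ admits positive scalar curvature if and only if its index $\alpha$ vanishes.
\end{cor}

\begin{proof}
The vanishing of $\alpha$ is necessary and the bordism theorem holds for any fundamental group \cite{RS94}. It therefore suffices to represent each $x\in\Omega_n^{spin}(B\Gamma)$ with $\alpha(x)=0$ by a manifold of positive scalar curvature.

First let $\Gamma=V\times\zed^k$. Products with coordinate subtori give isomorphisms
\[
\Omega_n^{spin}(B\Gamma)\cong\bigoplus_I\Omega^{spin}_{n-|I|}(BV),\qquad KO_n(C^*\Gamma)\cong\bigoplus_IKO_{n-|I|}(\real V),
\]
indexed by $I\subset\{1,\dots,k\}$ and compatible with $\alpha$ (cf.\ \cite{JS}). Theorem \ref{thm:bordism} applies to each component of $x$.

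In general, let $\Gamma_i$ be the vertex groups and $\Gamma_J=\prod_{i\in J}\Gamma_i$ for a clique $J$. The space $B\Gamma$ is the union of the $B\Gamma_J$ \cite{Dav}, and $B\Gamma_+$ splits stably and naturally as $\bigvee_J\bigwedge_{i\in J}B\Gamma_i$ \cite{BBCG}. The retraction $e_J:\Gamma\rightarrow\Gamma_J\subset\Gamma$ induces the projection onto the summands indexed by the subsets of $J$. By inclusion--exclusion, $x$ is an integral linear combination of the $(e_J)_*x$. Each of these comes from a class of index zero in $\Omega_n^{spin}(B\Gamma_J)$, to which the first case applies.
\end{proof}

\begin{cor}
\label{cor:finite}
Let $G$ be a finite group whose Sylow $2$-subgroups are elementary abelian and whose other Sylow subgroups are cyclic, for example $SL_2(\field_{2^r})$. Then the Gromov--Lawson--Rosenberg conjecture holds for spin manifolds with fundamental group $G$.
\end{cor}

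\begin{proof}
By \cite[Proposition 1.5]{KS}, such a manifold admits positive scalar curvature if its coverings associated to the Sylow subgroups do. Their indices are restrictions of the index of the manifold. Theorem \ref{thm:main} applies at the prime $2$, and the theorem for cyclic groups \cite{KS,BGS} applies at the odd primes.
\end{proof}

\appendix
\section{A curvature calculation}
\label{sect:curvature}

\begin{prop}
\label{prop:curvature}
Let $E$ be a Euclidean vector bundle of rank $m+1\geq4$ over a closed manifold $B$, and let $\gamma$ be a section transverse to zero. Then the hypersurface
\[
H=\{(p,l)\in P(E)\mid\gamma(p)\perp l\}
\]
is cut out transversally and admits a metric of positive scalar curvature.
\end{prop}

\begin{proof}
Choose a metric connection on $E$ and set $A=\nabla\gamma:TB\rightarrow E$. By transversality, $B$ has a metric $g_B$ for which $AA^*=1$ along $\gamma^{-1}(0)$. For $\epsilon>0$, give the sphere bundle $S(E)$ the connection metric with unit fibres and base metric $\epsilon^{-2}g_B$. Put
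\[
y=\gamma/\epsilon,\qquad\varrho=|y|,\qquad F(p,e)=\langle y(p),e\rangle.
\]
The double cover of $H$ is $\widetilde H=F^{-1}(0)$, which is given the induced metric. All the metrics below are invariant under $e\mapsto-e$, and all estimates are uniform as $\epsilon\rightarrow0$.

At $p\in B$, use normal coordinates for $\epsilon^{-2}g_B$ and trivialize $E$ by radial parallel transport. Along the fibre over $p$, the metric agrees with that of $\real^{\dim B}\times S^m$, and its first two derivatives differ from those of the product by $O(\epsilon^2)$. Moreover, $y(p+a)=y(p)+Aa+O(\epsilon|a|^2)$ and $\varrho=O(\epsilon^{-1})$. Write tangent vectors as pairs $(a,w)$, with $a$ horizontal and $w\perp e$ vertical. On $\widetilde H$ this gives
\[
\mathrm{grad}\,F=(A^*e,y),\qquad\mathrm{Hess}\,F\big((a,w),(a,w)\big)=2\langle Aa,w\rangle+O(\epsilon).
\]
The gradient is bounded away from zero, which proves transversality. With $N$ the unit normal and $I\!I$ the second fundamental form, the Gauss equation reads
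\[
\scal_{\widetilde H}=m(m-1)-2\,\mathrm{Ric}(N,N)+(\mathrm{tr}\,I\!I)^2-|I\!I|^2+O(\epsilon^2).
\]
It will be shown that
\begin{equation}
\label{eqn:scal}
\scal_{\widetilde H}=(m-1)(m-2)-\frac{2}{(1+\varrho^2)^2}+o(1).
\end{equation}

Where $\varrho\geq\epsilon^{-1/2}$, the normal is vertical up to $O(\varrho^{-1})$ and $I\!I=O(\varrho^{-1})$, so (\ref{eqn:scal}) holds.

Where $\varrho\leq\epsilon^{-1/2}$, one has $|\gamma|\leq\epsilon^{1/2}$. Up to an error $o(1)$, one may therefore assume that $AA^*=1$ and identify $(\ker A)^\perp$ with $E_p$. Then $|\mathrm{grad}\,F|^2=1+\varrho^2$ and $\mathrm{Ric}(N,N)=(m-1)\varrho^2/(1+\varrho^2)$. Write $y=\varrho e'$ with $e'\perp e$ a unit vector, and let $L\subset E_p$ be the orthogonal complement of $e$ and $e'$. The tangent space of $\widetilde H$ is the orthogonal sum of $\ker A$, of $L\oplus L$, and of the plane with orthonormal basis
\[
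(e',0),\qquad(1+\varrho^2)^{-1/2}(-\varrho e,e').
\]
The form $2\langle Aa,w\rangle$ respects this decomposition. It vanishes on the first summand, has eigenvalues $\pm1$ on the second, each with multiplicity $m-1$, and has eigenvalues $\pm(1+\varrho^2)^{-1/2}$ on the third. Hence
\[
\mathrm{tr}\,I\!I=0,\qquad|I\!I|^2=\frac{2(m-1)}{1+\varrho^2}+\frac{2}{(1+\varrho^2)^2},
\]
and (\ref{eqn:scal}) follows. For $m\geq4$, the scalar curvature is thus positive for small $\epsilon$.

For $m=3$, the main term of (\ref{eqn:scal}) is non-negative and vanishes only at $\varrho=0$. Let $\psi=(1+\varrho^2)^{-1}$. The Hessian of $\varrho^2$ on $S(E)$ is $2|Aa|^2+O(\epsilon\varrho)$, and $I\!I$ is bounded. Hence $|d\psi|$ and $\Delta\psi=\mathrm{div}\,\mathrm{grad}\,\psi$ are bounded on $\widetilde H$, and $\Delta\psi=-2m+O(\varrho)+o(1)$ near $\varrho=0$. Fix $\varrho_0>0$ such that $\Delta\psi\leq-1$ for $\varrho\leq\varrho_0$ and small $\epsilon$. With $n=\dim H\geq2$, multiplying the metric by $\exp(2\delta\psi)$ gives scalar curvature
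\[
\exp(-2\delta\psi)\big(\scal_{\widetilde H}-2(n-1)\delta\,\Delta\psi-(n-1)(n-2)\delta^2|d\psi|^2\big).
\]
There are constants $c,C>0$, independent of $\epsilon$ and of $\delta\in(0,1)$, such that the bracket is at least $2\delta-C\delta^2+o(1)$ for $\varrho\leq\varrho_0$, and at least $c-C\delta+o(1)$ for $\varrho\geq\varrho_0$. It is positive everywhere if first $\delta$ and then $\epsilon$ are chosen small enough.
\end{proof}

\end{document}
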